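# Isolated singularities of the capillary equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the behaviour of unbounded solutions of the capillary equation with negative gravity at an isolated singularity, in every dimension and with no assumption of symmetry, sign or growth. Up to sign, such a solution differs from the singular solution of Concus and Finn by $O(e^{-c/|x|^2})$ for every $c<\frac12\sqrt{n+1}$, and this threshold is optimal. We also construct an infinite dimensional family of unbounded solutions which are not rotationally symmetric. Thus the uniqueness conjectured by Concus and Finn holds to all orders at the singular point, but fails as an exact statement.

## 1. Introduction

Isolated singularities of minimal graphs are removable, by a theorem going back to Bers [B]. The situation is different for the equation of a pendent liquid drop,
$$H_1[u]:=\operatorname{div}\frac{Du}{\sqrt{1+|Du|^2}}=-(n-1)u,\qquad x\in\mathbf R^n,\ n\ge2. \tag{1.1}$$
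Every equation $H_1[u]=-\kappa u$ with $\kappa>0$ reduces to (1.1) by a dilation, and $-u$ is a solution whenever $u$ is. In 1975 Concus and Finn [CF1] found a rotationally symmetric solution
$$U(r)=\frac1r+O(r^3),\qquad r=|x|,$$
in a punctured ball. They conjectured that, up to trivial transformations, it is the only solution with a nonremovable isolated singularity; see [CF2, F].

The rotationally symmetric case is well understood. Concus and Finn [CF2] proved a conditional uniqueness theorem. Bidaut-Véron [BV] improved it and continued $U$ to all $r>0$. Uniqueness among symmetric solutions was proved by Nickolov [N]; see also Riera and Risler [RR] for a treatment by dynamical systems. These works concern an ordinary differential equation. For a general solution we know of no earlier bound on the growth at the singularity, nor of a proof that an unbounded solution has a limit there.

Our main result (Theorem 6.1) is that if $u$ solves (1.1) in a punctured ball and is unbounded near the origin, then for one choice of sign
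$$\pm u(x)=U(|x|)+O\big(e^{-c/|x|^2}\big)\qquad\text{for every }c<\tfrac12\sqrt{n+1}. \tag{1.2}$$
The error term cannot be omitted. There is an infinite dimensional family of unbounded solutions which are not rotationally symmetric, and (1.2) fails in general for $c>\frac12\sqrt{n+1}$ (Theorem 7.1). These two theorems settle the question of Concus and Finn for solutions defined near the singular point. As a first step we obtain the interior estimate $|u(0)|\le C(n)/r$ for all solutions in a ball $B_r(0)$ with $r\le1$ (Theorem 3.1).

The method comes from the work of Dai, Trudinger and Wang [DTW] on the mean curvature measure. They treat $H_1[u]$ as a measure, whose mass on a set is a flux and so cannot exceed the perimeter. On a level set along which $u$ is steep the two nearly agree, and comparison with the isoperimetric inequality leads to pointwise bounds. For (1.1) this measure is $-(n-1)u\,dx$. After a blow-up, mass and perimeter agree exactly:
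$$P(\{v>a\})=(n-1)\int_{\{v>a\}}v. \tag{1.3}$$
We use this identity, and its local form, both to bound $u$ and to identify its level sets. Since $u$ may change sign, it need not be subharmonic in the sense of [DTW], so we prove the required statements directly.

Section 2 sets up the blow-up, and Section 3 contains the interior estimate. In Section 4 we show that the high level sets are close to balls. This still leaves limits such as the dipole $2x_1/|x|^2$, whose level sets all pass through the singular point. To exclude them we show in Section 5 that the graph is smooth across the vertical axis at large heights, and then use a conservation law in Section 6, where (1.2) is proved. The nonsymmetric solutions are constructed in Section 7. Bounded solutions are discussed in Section 8.

Our result is analogous to the asymptotic symmetry theorems of Caffarelli, Gidas and Spruck [CGS] for semilinear equations, and of Korevaar, Kusner and Solomon [KKS] for ends of constant mean curvature. The conservation law is a version of the balancing formula in [KKS]. We also use a doubling argument as in [PQS], the proof of the Heintze–Karcher inequality in [MR], and the perturbation scheme of [CHS].

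## 2. Rescaled solutions

Throughout the paper $m=n-1$, and $\alpha_n$ is the volume of the unit ball in $\mathbf R^n$. Solutions are of class $C^2$, and hence analytic. We write
$$W=\sqrt{1+|Du|^2},\qquad T=Du/W,\qquad N=(-T,1/W),$$
and regard $N$ as a field on $\mathbf R^{n+1}$ independent of the height $t$.

For a set $F$ of locally finite perimeter, $\partial F$ denotes the support of $|D\chi_F|$ and $\nu$ the outer normal. We say that $\partial F$ has mean curvature $H$ in an open set $O$ if
$$\int \operatorname{div}_{\partial F}X\,|D\chi_F|=\int H\,X\cdot\nu\,|D\chi_F|$$
for all vector fields $X\in C^1_c(O)$. Equation (1.1) says that the boundary of the subgraph $\{t<u(x)\}$ has mean curvature $mt$.

The set $F$ is a *$\Lambda$-minimizer* in $O$ if $P(F;O')\le P(F';O')+\Lambda|F\triangle F'|$ whenever $F\triangle F'\Subset O'\Subset O$. We begin by recalling the standard properties of these sets [M, Chapters 21, 26, 28].

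**Lemma 2.1.** *Let $O\subset\mathbf R^{n+1}$ be open.*

*(i) Every sequence of $\Lambda$-minimizers $F_j$ in $O$ has a subsequence converging in $L^1_{loc}$ to a $\Lambda$-minimizer $F$, with $|D\chi_{F_j}|\rightharpoonup|D\chi_F|$. A point of $O$ lying on every $\partial F_j$ lies on $\partial F$.*

*(ii) The boundary of a $\Lambda$-minimizer has Lebesgue measure zero. It is a $C^{1,\gamma}$ hypersurface near each point where a ball touches it from one side. If $n\le6$, it is $C^{1,\gamma}$ everywhere.*

The assertion about touching balls uses the fact that a minimizing cone whose boundary lies in a half-space is flat [G, Chapter 15]. By Reshetnyak's continuity theorem, the boundaries in (i) converge as varifolds.

Now let $u_j$ be solutions of (1.1), let $x_j\in\mathbf R^n$ and $\lambda_j\to\infty$, and put
$$v_j(y)=\lambda_j^{-1}u_j(x_j+y/\lambda_j).$$
Let $T_j(y)$ and $N_j(y)$ be the fields $T$ and $N$ of $u_j$ at $x_j+y/\lambda_j$. Then
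$$\operatorname{div}T_j=-mv_j,\qquad \operatorname{div}(v_jT_j)+mv_j^2=T_j\cdot Dv_j\ge|Dv_j|-\lambda_j^{-2}. \tag{2.1}$$
Given numbers $a_j$, let
$$F_j=\{(y,z):\ z<\lambda_j^2(v_j(y)-a_j)\}.$$
This is the subgraph of $u_j$, magnified by the factor $\lambda_j$ about the point $(x_j,a_j\lambda_j)$.

**Lemma 2.2.** *Suppose that on each compact subset of an open set $\Omega\subset\mathbf R^n$ the functions $v_j$ are defined and uniformly bounded for large $j$. Then, along a subsequence, $v_j\to v$ a.e. and in $L^1_{loc}(\Omega)$, and $T_j$, $N_j$ have weak\* limits $T_\infty$, $N_\infty$ with*
$$|T_\infty|\le|N_\infty|\le1,\qquad \operatorname{div}T_\infty=-mv.$$
*If $a_j\to a$, then a further subsequence of $F_j$ converges locally in $\Omega\times\mathbf R$, as in Lemma 2.1, to a set $F$. Its boundary has constant mean curvature $ma$, and, with inclusions understood up to null sets,*
$$\{v>a\}\times\mathbf R\subset F\subset\{v\ge a\}\times\mathbf R, \tag{2.2}$$
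$$|D\chi_F|=mv\chi_F-\operatorname{div}(\chi_FN_\infty). \tag{2.3}$$

**Proof.** Testing the inequality in (2.1) with a cut-off function shows that $v_j$ is bounded in $BV_{loc}(\Omega)$. The first assertion follows.

The unit field $N_j$ is the outer normal on $\partial F_j$, and $\operatorname{div}N_j=mv_j$. By the divergence theorem $F_j$ is locally a $\Lambda$-minimizer, with $\Lambda$ independent of $j$, and
$$|D\chi_{F_j}|=mv_j\chi_{F_j}-\operatorname{div}(\chi_{F_j}N_j).$$
We apply Lemma 2.1. Since $v_j$ and $\chi_{F_j}$ converge strongly, we obtain (2.3). The mean curvature of $\partial F_j$ is $m(a_j+\lambda_j^{-2}z)$, so that of $\partial F$ is $ma$. Finally (2.2) follows from the convergence $v_j\to v$ a.e. $\square$

We write $G_a=\{v>a\}$, and call $a$ *regular* if $|\{v=a\}|=0$. All but countably many values are regular. For regular $a$ we have $F=G_a\times\mathbf R$. Hence $\partial G_a$ has mean curvature $ma$ in $\Omega$, and
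$$|D\chi_{G_a}|=mv\chi_{G_a}+\operatorname{div}(\chi_{G_a}T_\infty)\quad\text{in }\Omega. \tag{2.4}$$
This is the local form of (1.3).

## 3. A uniform estimate

**Theorem 3.1.** *There is a constant $C$, depending only on $n$, such that every solution of (1.1) in a ball $B_r(x_0)$ with $r\le1$ satisfies $|u(x_0)|\le C/r$.*

**Proof.** Otherwise there are solutions $u_j$ in closed balls $\overline B_{r_j}(0)$, $r_j\le1$, with $r_j|u_j(0)|\to\infty$. Let $x_j$ be a maximum point of $(r_j-|x|)|u_j(x)|$, and let $d_j=r_j-|x_j|$. After a change of sign we may assume $\lambda_j:=u_j(x_j)>0$. Then $\lambda_jd_j\to\infty$, $v_j(0)=1$, and $|v_j|\le2$ for $|y|<\lambda_jd_j/2$.

Apply Lemma 2.2 with $\Omega=\mathbf R^n$ and $a_j=1$. The origin lies on $\partial F$, so $F$ has positive measure. By (2.2),
$$M:=\operatorname{ess\,sup}v\in[1,2].$$
Choose a regular value $a$ with $mM/n<a<M$. Then $G=G_a$ has positive measure, and by Lemma 2.1 we may take it to be open.

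Let $\varphi=e^{-\varepsilon|y|}$ with $0<\varepsilon<ma$. We test (2.4) with $\varphi$, which is justified by cutting off at infinity. This gives
$$0<(ma-\varepsilon)\int_G\varphi\le\int\varphi\,|D\chi_G|\le(mM+\varepsilon)\int_G\varphi. \tag{3.1}$$
In particular $\partial G$ is not empty.

Every point of $G$ has the form $\xi-\ell\nu(\xi)$, where $\xi$ is a nearest point of $\partial G$ and $\ell$ is the distance to it. By Lemma 2.1(ii), applied to $G\times\mathbf R$, and elliptic regularity, $\partial G$ is smooth near $\xi$. Its principal curvatures there satisfy $\kappa_i\le1/\ell$ and $\sum\kappa_i=ma$. Hence $\ell\le1/a$, and the Jacobian of $(\xi,\ell)\mapsto\xi-\ell\nu(\xi)$ satisfies
$$0\le\prod_i(1-\ell\kappa_i)\le(1-a\ell)^m.$$
By the area formula,
$$\int_G\varphi\le e^{\varepsilon/a}\int_0^{1/a}(1-a\ell)^m\,d\ell\ \int\varphi\,|D\chi_G|=\frac{e^{\varepsilon/a}}{na}\int\varphi\,|D\chi_G|.$$
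Combining this with (3.1) and letting $\varepsilon\to0$, we find $na\le mM$. This contradicts the choice of $a$. $\square$

## 4. Level sets near the singularity

In Sections 4–6, $u$ is a solution of (1.1) in $B_\rho\setminus\{0\}$ and $\Sigma$ is its graph. After decreasing $\rho$ we may assume that $u$ is smooth up to $\partial B_\rho$. By Theorem 3.1,
$$|u(x)|\le C/|x|. \tag{4.1}$$
Since $|T|\le1$, the flux through $\partial B_r$ tends to zero with $r$. So (1.1) holds in $B_\rho$ in the sense of distributions, and the measure $H_1[u]$ has no atom at the origin.

We also have, for every interval $I$ and every $r<\rho$,
$$\mathcal H^n\big(\Sigma\cap(B_r\times I)\big)\le Cr^{n-1}(|I|+r). \tag{4.2}$$
Indeed, let $I=(b,b+\ell)$. Multiply (1.1) by $\min\{(u-b)^+,\ell\}$, integrate over $B_r\setminus B_\varepsilon$, and let $\varepsilon\to0$. We get
$$\int_{B_r\cap\{u\in I\}}T\cdot Du\le\ell\Big(|\partial B_r|+m\int_{B_r}|u|\Big)\le C\ell r^{n-1},$$
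and (4.2) follows from $W\le T\cdot Du+1$.

By a *blow-up* of $u$ we mean a limit $v$ given by Lemma 2.2 with $u_j=u$, $x_j=0$ and $\Omega=\mathbf R^n\setminus\{0\}$. It satisfies $|v|\le C/|y|$. Estimate (4.2) is invariant under dilations and vertical translations, so it holds for each $\partial F_j$. Consequently no area concentrates on the *axis* $\{0\}\times\mathbf R$, and $\partial F_j\to\partial F$ as varifolds in all of $\mathbf R^{n+1}$.

**Lemma 4.1.** *Let $v$ be a blow-up of $u$. Then either $v\le0$ a.e., or for every $a>0$ the set $G_a$ is a ball of radius $1/a$ whose closure contains the origin. In both cases every $a>0$ is regular.*

**Proof.** There are three steps.

**Step 1.** Let $a>0$ be regular. The set $G_a$ is bounded, and $P(G_a;B_r)\le Cr^{n-1}$ by (4.2). We claim that it is a union of finitely many disjoint open balls of radius $1/a$.

Suppose $n\ge3$. Cutting off a test field in $B_r$ produces an error $O(r^{n-2})$, so $\partial G_a$ has mean curvature $ma$ in all of $\mathbf R^n$. By the theorem of Delgadino and Maggi [DM], a set of finite volume and finite perimeter with constant distributional mean curvature is a finite union of disjoint balls of equal radii. This proves the claim.

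Suppose $n=2$. By Lemma 2.1, $\partial G_a\setminus\{0\}$ is a smooth embedded curve of curvature $a$, closed in $\mathbf R^2\setminus\{0\}$. Each component is a circle of radius $1/a$, possibly with the origin removed, and $G_a$ lies on its inner side. Two of these circles cannot cross, for they would meet at a point other than the origin. So they bound disjoint discs, and the claim follows.

**Step 2.** Let $k(a)$ be the number of balls. Test (2.4) with functions equal to $1$ near $\overline G_a\setminus B_r$ and vanishing near the origin, and let $r\to0$. We obtain (1.3), that is,
$$P(G_a)=ma|G_a|+m\int_a^\infty|G_b|\,db.$$
Since $|G_a|=k(a)\alpha_na^{-n}$ and $P(G_a)=k(a)n\alpha_na^{-m}$, this reads
$$k(a)=ma^m\int_a^\infty k(b)b^{-n}\,db.$$
The right side is continuous in $a>0$, and is an integer on a dense set. Hence $k$ is constant. If $k=0$, then $v\le0$ a.e.

Let $k\ge1$, and let $a<b<2a$ be regular. Each ball of $G_b$ lies in a ball of $G_a$, and no ball of $G_a$ can hold two of them. So each ball of $G_a$ holds exactly one. By iteration, $v$ is unbounded on every ball of $G_a$. As $|v|\le C/|y|$, the closure of every such ball contains the origin. Therefore $k=1$, or $k=2$ and the two balls are tangent at the origin.

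**Step 3.** Suppose $k=2$. As $a\to0$ the two balls increase to complementary half-spaces, so $v>0$ a.e. Fix a regular $a$ and let $G'=G_a\cup B_r$. Since $|T_\infty|\le1$,
$$P(G_a)=m\int_{G_a}v\le m\int_{G'}v=-\int_{G'}\operatorname{div}T_\infty\le P(G').$$
But $P(G')=P(G_a)-2\alpha_mr^m+O(r^{m+1})$ as $r\to0$, a contradiction.

Thus $k=1$. For arbitrary $a>0$, approximation by regular values from both sides shows that $\{v>a\}$ and $\{v\ge a\}$ agree a.e. with the same ball of radius $1/a$. $\square$

The next lemma shows that the alternative does not depend on the blow-up. Its proof follows the idea of [DTW, Theorem 3.2].

**Lemma 4.2.** *If $u$ is not bounded from above, then the second alternative of Lemma 4.1 holds for every blow-up.*

**Proof.** Let $A_t=\{u>t\}$ and $\beta(t)=t^n|A_t|$. For $t>0$ the set $\{u=t\}$ has measure zero by (1.1), so $\beta$ is continuous. Along a blow-up sequence, $\beta(\lambda_j)\to|G_1|$, which is $0$ or $\alpha_n$. The set of limit values of $\beta$ at infinity is connected. So either $\beta\to\alpha_n$, and we are done, or $\beta\to0$.

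Suppose $\beta\to0$, and let $\varepsilon=\frac12\alpha_n^{1/n}$. For large $b$ we have $|A_b|\le\varepsilon^nb^{-n}$ and $A_b\Subset B_\rho$. By the isoperimetric inequality,
$$m\int_{A_b}u\le m\int_0^\infty\min\{|A_b|,\varepsilon^n\tau^{-n}\}\,d\tau=n\varepsilon|A_b|^{m/n}\le\tfrac12P(A_b).$$
For large $t$ we test (1.1) with $\varphi=\min\{(u-t)^+,\ell\}$, which belongs to $W^{1,1}_0(B_\rho)$ by (4.2). The co-area formula gives
$$\int|D\varphi|\le|A_t|+m\int u\varphi=|A_t|+m\int_t^{t+\ell}\!\!\int_{A_b}u\,dx\,db\le|A_t|+\frac12\int|D\varphi|.$$
Apply the Sobolev and Hölder inequalities and let $\ell\to\infty$. The function $Q(t)=\int(u-t)^+$ then satisfies
$$Q\le C|A_t|^{1+1/n}=C(-Q')^{1+1/n}.$$
So $(Q^{1/(n+1)})'\le-1/C$ as long as $Q>0$. Hence $Q$ vanishes for large $t$, and $u$ is bounded from above, contrary to assumption. $\square$

## 5. Convergence to a cylinder

In this section we assume that $u$ is not bounded from above. The closure of $\Sigma$ might contain part of the axis, and for $n=2$ it might have an edge there. We first show that the axis does not contribute to the first variation.

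**Lemma 5.1.** *The boundary of the subgraph of $u$ has mean curvature $mt$ in all of $B_\rho\times\mathbf R$.*

**Proof.** For $X\in C^1_c(B_\rho\times\mathbf R)$ let
$$\mathcal V(X)=\int_\Sigma\big(\operatorname{div}_\Sigma X-mt\,X\cdot N\big).$$
This vanishes when $X$ is supported away from the axis. Thus $\mathcal V(X)=\mathcal V(\eta_rX)$, where $\eta_r(x)$ is supported in $B_r$, equals $1$ in $B_{r/2}$, and satisfies $|D\eta_r|\le C/r$. Applying (4.2) on intervals of length $r$, we get
$$|\mathcal V(X)|\le Cr^{n-2}\Big(\int|X(0,t)|\,dt+o(1)\Big)\qquad\text{as }r\to0.$$
This proves the lemma for $n\ge3$.

Let $n=2$. Then $\mathcal V(X)=\int X(0,t)\cdot f(t)\,dt$ for a bounded vector function $f$. Let $t_0$ be a Lebesgue point of $f$. Take a blow-up $v$, and apply Lemma 2.2 with $a_j=t_0/\lambda_j\to0$, so that the magnification is about $(0,t_0)$. In the limit,
$$\int\operatorname{div}_{\partial F}X\,|D\chi_F|=f(t_0)\cdot\int X(0,z)\,dz.$$
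To prove $f(t_0)=0$, it is therefore enough to show that $F$ contains a neighbourhood of the axis or is a half-space.

If the origin is interior to one of the discs $G_a$, $a>0$, then $F$ contains a neighbourhood of the axis by (2.2). Otherwise all these discs are tangent at the origin. After a rotation,
$$\{v>0\}=\Pi:=\{y_1>0\},\qquad v=2y_1/|y|^2\ \text{ in }\Pi.$$
Now apply Lemma 4.1 to $-u$. Either $v<0$ a.e. in $\{y_1<0\}$, or $v=0$ a.e. there. In the first case (2.2) gives $F=\Pi\times\mathbf R$.

Consider the second case. Passing to the limit in (2.1), we find $T_\infty\cdot Dv\ge|Dv|$ in $\Pi$. So $T_\infty=Dv/|Dv|$ in $\Pi$, and this field has boundary value $e_1$ on $\partial\Pi\setminus\{0\}$. Since $\operatorname{div}T_\infty=-v$ is locally integrable, the normal component of $T_\infty$ has no jump across $\partial\Pi$. Hence the field equal to $e_1$ in $\Pi$ and to $T_\infty$ outside $\Pi$ is divergence free in $\mathbf R^2$.

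Write this field as $(\partial_2\psi,-\partial_1\psi)$, where $\psi$ is $1$-Lipschitz and $\psi=y_2$ in $\overline\Pi$. Letting $b\to\pm\infty$ in
$$|\psi(y)-b|\le|y-(0,b)|,$$
we see that $\psi\equiv y_2$. Thus $N_\infty=(-e_1,0)$ for $y_1<0$.

By (2.3), $|D\chi_F|=\partial_1\chi_F$ in $\{y_1<0\}$, so the outer normal of $F$ there is $(-e_1,0)$. The same is true on $\partial F\cap\{y_1=0\}$, because $F\supset\Pi\times\mathbf R$. Hence $\chi_F$ is a nondecreasing function of $y_1$ alone, and $F$ is a half-space or all of $\mathbf R^3$. $\square$

Let $K_t$ be the closure of $\{u>t\}$, and let $h(\theta,t)$, $\theta\in S^m$, be its support function. We denote by $\nabla$ and $\Delta$ the covariant derivative and the Laplacian on $S^m$, and introduce
$$s=\tfrac12t^2,\qquad g=th,\qquad p=\partial_th,\qquad w=\sqrt{1+p^2},\qquad Z=\nabla^2g+gI. \tag{5.1}$$

**Lemma 5.2.** *At large heights $\overline\Sigma$ is a smooth hypersurface, whose slice at height $t$ is the boundary of the uniformly convex body $K_t$. As functions of $(\theta,s)$, $g$ and all its derivatives are bounded, $p\le0$, and*
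$$Z\to I,\qquad p\to0\qquad\text{as }s\to\infty, \tag{5.2}$$
*together with all derivatives. Moreover*
$$g_s=p+\frac g{2s},\qquad p_s=w^2\operatorname{tr}Z^{-1}+Z^{-1}(\nabla p,\nabla p)-mw^3. \tag{5.3}$$

**Proof.** Take any sequence $\lambda_j\to\infty$, and $a_j=1$. By Lemmas 4.1 and 4.2, a subsequence of $F_j$ converges to $G_1\times\mathbf R$, where $G_1$ is a unit ball. The boundaries converge as varifolds, with multiplicity one. By Lemma 5.1 they have mean curvature $m(1+\lambda_j^{-2}z)$, also across the axis.

Allard's regularity theorem [A] now shows that, on compact sets and for large $j$, $\partial F_j$ is a $C^{1,\gamma}$ graph over the cylinder, tending to zero. By the Schauder estimates the convergence is smooth. By (4.1), the slices of $\partial F_j$ at bounded heights stay in a fixed compact set. Since the sequence $\lambda_j$ was arbitrary, the first assertion follows.

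In the magnified picture the slice at height $z$ has support function $\lambda_jh(\theta,\lambda_j+z/\lambda_j)$. This converges smoothly to $1+c\cdot\theta$, where $c$ is the centre of $G_1$. Since $s=\frac12\lambda_j^2+z+\frac12\lambda_j^{-2}z^2$, we obtain the bounds on $g$ and (5.2). The bodies $K_t$ decrease, so $p\le0$.

Finally, parametrize $\overline\Sigma$ by $(h\theta+\nabla h,t)$, and let $Z_h=\nabla^2h+hI=Z/t$. The differential of this map sends a vector $e$ tangent to $S^m$ to $(Z_he,0)$, and sends $\partial_t-Z_h^{-1}\nabla p$ to $(p\theta,1)$. The outer normal is $(\theta,-p)/w$. Differentiating it in these directions, we find that the mean curvature is
$$\frac{\operatorname{tr}Z_h^{-1}}{w}+\frac{Z_h^{-1}(\nabla p,\nabla p)-p_t}{w^3}.$$
We equate this to $mt$ and use $\partial_t=t\partial_s$ to get the second equation in (5.3). The first follows from (5.1). $\square$

## 6. Asymptotic behaviour

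We now come to the main result.

**Theorem 6.1.** *Let $n\ge2$, and let $u\in C^2(B_\rho\setminus\{0\})$ be a solution of (1.1) which is unbounded near the origin. Then, after replacing $u$ by $-u$ if necessary,*
$$u(x)=U(|x|)+O\big(e^{-c/|x|^2}\big)\quad\text{as }x\to0,\qquad\text{for every }c<\tfrac12\sqrt{n+1}. \tag{6.1}$$

For the proof we need a stability property of the symmetric problem. For functions independent of $\theta$, system (5.3) becomes
$$g'=p+\frac g{2s},\qquad p'=f(g,p):=m\Big(\frac{w^2}g-w^3\Big). \tag{6.2}$$
The *error* of a pair of $C^1$ functions $(g,p)$ is the vector $e=\big(g'-p-\frac g{2s},\ p'-f(g,p)\big)$.

**Lemma 6.1.** *For each $K>0$ there is $s_0$ with the following property. Let $(g,p)$ and $(\tilde g,\tilde p)$ be pairs on $[\sigma,\sigma']$, $\sigma\ge s_0$, with errors $e$ and $\tilde e$. Let $\zeta=(\tilde g-g,\tilde p-p)$, and suppose that*
$$|g-1|+\Big|p+\frac1{2s}\Big|\le\frac K{s^2},\qquad|\zeta|\le\frac Ks.$$
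*Then, with $C$ depending only on $n$,*
$$|\zeta(\sigma)|\le C|\zeta(\sigma')|+C\int_\sigma^{\sigma'}|\tilde e-e|\,ds.$$

**Proof.** Write $\zeta=(\eta,q)$ and $\tilde e-e=(e_1,e_2)$. By Taylor's formula and the hypotheses,
$$\eta'=q+\frac\eta{2s}+e_1,\qquad q'=-m\eta+\frac{mq}{2s}+m\eta^2-\frac m2q^2+O(s^{-2}|\zeta|)+e_2.$$
Let
$$V=m\eta^2+q^2+m\eta q^2+\tfrac23m(m-1)\eta^3.$$
For large $s_0$, $V$ is comparable to $|\zeta|^2$. The coefficients are chosen so that the leading cubic terms in $V'$ cancel, and we are left with
$$V'=\frac ms|\zeta|^2+O(s^{-2}|\zeta|^2)+O(|\zeta||\tilde e-e|)\ge-C\sqrt V\,|\tilde e-e|.$$
The lemma follows by integration. $\square$

Lemma 6.1 also yields the solution $U$ in the form we need. The pair
$$\Big(1-\frac{m+4}{8ms^2},\ -\frac1{2s}\Big)$$
has error $O(s^{-3})$. Solve (6.2) backwards from $\sigma'$, with the value of this pair as initial datum. As long as the difference is at most $K/s$, the lemma bounds it by $C/s^2$. So the solution exists, with this bound, down to a point $s_0$ independent of $\sigma'$. Letting $\sigma'\to\infty$, we obtain a solution of (6.2) with
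$$g_U=1+O(s^{-2}),\qquad p_U=-\frac1{2s}+O(s^{-2}). \tag{6.3}$$
The function $h_U(t)=g_U/t$ decreases to zero, and we let $U(r)$ be its inverse. By Remark 6.1 below it is the solution of [CF1].

Let $L=-\Delta-m$. On spherical harmonics of degree $k\ge1$ it acts as multiplication by $\mu_k^2$, where
$$\mu_k=\sqrt{k(k+n-2)-m},\qquad\mu_1=0,\quad\mu_2=\sqrt{n+1}.$$

**Proof of Theorem 6.1.** We may assume that $u$ is not bounded from above, so that Lemma 5.2 applies. Decompose
$$g=g_0+g_1+g_\perp,\qquad p=p_0+p_1+p_\perp$$
into spherical harmonics of degree $0$, of degree $1$, and of degree at least $2$. Then $Z=g_0I+\nabla^2g_\perp+g_\perp I$ and $\operatorname{tr}Z=mg_0-Lg_\perp$. By (5.2), $g_0\to1$ and $g_\perp\to0$ smoothly. Below, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(S^m)$, and
$$E(s)=\|Lg_\perp\|^2+\langle Lp_\perp,p_\perp\rangle.$$
This quantity is comparable to $\|g_\perp\|_{H^2}^2+\|p_\perp\|_{H^1}^2$.

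**Step 1.** Apply the divergence theorem to a constant horizontal vector on the part of $\overline\Sigma$ between two large heights. The mean curvature is constant on each slice, and the normal of $\partial K_t$ has integral zero. So the mean curvature term vanishes. The upward conormal is $(p\theta,1)/w$, and we conclude that
$$t^{-m}\int_{S^m}\frac pw\,(\det Z)\,\theta\,d\theta$$
is independent of $t$. It tends to zero as $t\to\infty$, so it vanishes identically.

By (5.2), the function $(p/w)\det Z$ differs from $p$ by a function of $s$ alone and a term of size $o(1)(|p-p_0|+|Z-g_0I|)$. Taking components of degree $1$, we obtain
$$\|p_1\|\le o(1)\sqrt E. \tag{6.4}$$

**Step 2.** By (5.2) and (6.4), the second equation in (5.3) can be written as
$$p_s=f(g_0,p_0)+Lg_\perp+R,\qquad\|R\|\le o(1)\sqrt E. \tag{6.5}$$
Let $J=\langle Lg_\perp,p_\perp\rangle$. Then
$$E\ge\|Lg_\perp\|^2+\mu_2^2\|p_\perp\|^2\ge2\mu_2|J|,$$
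and
$$J'=E+\frac J{2s}+\langle Lg_\perp,R\rangle=(1+o(1))E.$$
Thus $J$ is eventually nondecreasing. Since $J\to0$, we have $J\le0$ for large $s$. For any $0<\mu<\mu_2$ it follows that $|J|'\le-2\mu|J|$ for large $s$, and hence
$$\int_s^\infty E\le2|J(s)|\le Ce^{-2\mu s}.$$

All derivatives of $g$ and $p$ are bounded. By interpolation on the sets $S^m\times[s,s+1]$, with an arbitrarily small loss in the exponent,
$$\|g_\perp\|_{C^2}+\|p-p_0\|_{C^2}=O(e^{-\mu s})\qquad\text{for every }\mu<\mu_2. \tag{6.6}$$
The component $h_1=g_1/t$ of $h$ tends to zero, and $\partial_th_1=p_1$. Integrating from infinity, we find that $g_1=O(e^{-\mu s})$ as well.

**Step 3.** Take averages over $S^m$. By (5.3), (6.5) and (6.6), the pair $(g_0,p_0)$ has error $O(e^{-\mu s})$. We claim that
$$\delta(s):=|g_0-1|+|p_0|=O(1/s). \tag{6.7}$$
We know that $\delta(s)\to0$. Suppose that $s_j\delta(s_j)\to\infty$ for a sequence $s_j\to\infty$. By Gronwall's inequality, a subsequence of $(g_0-1,p_0)(s_j+\cdot)/\delta(s_j)$ converges locally uniformly on $\mathbf R$ to a nonzero solution of
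$$\eta'=q,\qquad q'=-m\eta.$$
For such a solution $q$ changes sign. This is impossible since $p_0\le0$, and (6.7) is proved.

We can now apply Lemma 6.1 to $(g_U,p_U)$ and $(g_0,p_0)$, and let $\sigma'\to\infty$. We obtain $g_0-g_U=O(e^{-\mu s})$. Together with Step 2 this gives
$$g(\theta,s)=g_U(s)+O(e^{-\mu s})\qquad\text{for every }\mu<\mu_2. \tag{6.8}$$

**Step 4.** By (6.8), $K_t$ lies between the balls of radii $h_U(t)\pm Ce^{-\mu s}$ centred at the origin. In particular it is a neighbourhood of the origin for all large $t$, so $u(x)\to+\infty$ as $x\to0$.

For small $x$ put $t=u(x)$. Then $x\in\partial K_t$, so $|x|=h_U(t)+O(e^{-\mu s})$. By (6.3) we have $U'(r)=O(r^{-2})$ and $s=\frac12|x|^{-2}+O(1)$. Therefore
$$u(x)-U(|x|)=O\big(|x|^{-2}e^{-\mu/(2|x|^2)}\big).$$
Since $\mu<\sqrt{n+1}$ is arbitrary, (6.1) follows. $\square$

**Remark 6.1.** If $u$ is rotationally symmetric, the error in Step 3 is zero, and Lemma 6.1 gives $u=U$ near the origin. This recovers the uniqueness theorem for symmetric solutions [N].

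## 7. Existence of nonsymmetric solutions

Let $\mathcal C=S^m\times[S,\infty)$. For $l=0,2$, let $X^l_\mu$ be the space of functions on $\mathcal C$ with finite norm
$$\|\varphi\|_{l,\mu}=\sup_{\sigma\ge S}e^{\mu(\sigma-S)}\|\varphi\|_{C^{l,1/2}(S^m\times[\sigma,\sigma+1])}.$$
Let $\pi_k$ be the projection onto spherical harmonics of degree at least $k$.

**Lemma 7.1.** *Let $k\ge2$ and $\mu_{k-1}<\mu<\mu_k$. For $\Phi\in X^0_\mu$ and $\psi\in\pi_kC^{2,1/2}(S^m)$, the problem*
$$\varphi_{ss}-L\varphi=\Phi,\qquad\pi_k\varphi(\cdot,S)=\psi$$
*has a unique solution in $X^2_\mu$. It satisfies $\|\varphi\|_{2,\mu}\le C(\|\Phi\|_{0,\mu}+\|\psi\|_{C^{2,1/2}})$, with $C$ independent of $S$.*

**Proof.** The components of degree less than $k$ solve finitely many ordinary differential equations, whose characteristic roots have real parts in $(-\mu,\mu)$. Each has exactly one solution of order $e^{-\mu s}$, given by variation of constants from infinity.

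On the range of $\pi_k$ we use $e^{-(s-S)\sqrt L}\psi$ and the Dirichlet Green kernel of the half-line. As an operator on $L^2(S^m)$, this kernel has norm at most $e^{-\mu_k|s-\sigma|}/(2\mu_k)$. This gives a unique decaying solution, with the weighted bound in $L^2(S^m)$. The local Schauder estimates complete the proof. $\square$

**Theorem 7.1.** *Let $n\ge2$. For every large $S$ there is $\delta>0$ such that each $\psi\in\pi_2C^{2,1/2}(S^m)$ of norm less than $\delta$ determines a solution $u_\psi$ of (1.1) in a punctured neighbourhood of the origin, with the following properties.*

*(i) $u_\psi(x)\to+\infty$ as $x\to0$.*

*(ii) Different $\psi$ give different germs at the origin. If $\psi\ne0$, then $u_\psi$ is not rotationally symmetric in any punctured ball.*

*(iii) Given $c>\frac12\sqrt{n+1}$, one can choose $S$ and $\psi$ so that $u_\psi-U$ is not $O(e^{-c/|x|^2})$.*

**Proof.** Substitute $g=g_U+\varphi$ and $p=g_s-g/(2s)$ in the second equation of (5.3). It takes the form
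$$\varphi_{ss}-L\varphi=\mathcal R(\varphi), \tag{7.1}$$
where $\mathcal R(\varphi)$ is an analytic function of $s$ and of the derivatives of $\varphi$ up to second order, and $\mathcal R(0)=0$. By (6.2) and (6.3), the linear part of $\mathcal R$ has coefficients of size $O(1/s)$ in $C^1$. Hence, for $\mu\ge1$ and $\varphi,\tilde\varphi\in X^2_\mu$ of small norm in $X^2_1$,
$$\|\mathcal R(\varphi)-\mathcal R(\tilde\varphi)\|_{0,\mu}\le C\big(S^{-1}+\|\varphi\|_{2,1}+\|\tilde\varphi\|_{2,1}\big)\|\varphi-\tilde\varphi\|_{2,\mu}. \tag{7.2}$$

We use Lemma 7.1 with $k=2$ and $\mu=1$. For large $S$ and small $\delta$, the contraction principle gives a solution of (7.1) with
$$\pi_2\varphi(\cdot,S)=\psi,\qquad\|\varphi\|_{2,1}\le C\delta.$$
The equation is elliptic along $\varphi$, so $\varphi$ is analytic for $s>S$.

If $\delta S$ is small, then on $\mathcal C$ we have $g>0$, $Z>0$, and
$$p\le p_U+C\delta e^{-(s-S)}<0.$$
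So $h=g/t$ is the support function of a family of uniformly convex bodies $K_t$, which contain the origin in their interiors and shrink to it with nonzero normal velocity. Their boundaries foliate a punctured neighbourhood of the origin. Define $u_\psi=t$ on $\partial K_t$. By the computation in Lemma 5.2, $u_\psi$ solves (1.1), and (i) holds.

The germ of $u_\psi$ determines $\varphi$ for large $s$. By analyticity it determines $\varphi$ on $\mathcal C$, and hence $\psi$. If the germ is rotationally symmetric, then $\pi_2\varphi$ vanishes for large $s$, and so $\psi=0$. This proves (ii).

For (iii), fix $\mu$ with $\mu_2<\mu<\min\{2c,\mu_3\}$, and let $\psi\neq0$ be a spherical harmonic of degree $2$. Suppose $u_\psi-U=O(e^{-c/|x|^2})$. Comparing level sets, we get $\varphi=O(e^{-\mu s})$. We may regard (7.1) as a linear homogeneous elliptic equation for $\varphi$ with uniformly Hölder coefficients, so the Schauder estimates give $\varphi\in X^2_\mu$. Since $\pi_3\varphi(\cdot,S)=0$, Lemma 7.1 with $k=3$ and (7.2) yield
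$$\|\varphi\|_{2,\mu}\le C_\mu(S^{-1}+\delta)\|\varphi\|_{2,\mu}.$$
If $S$ is large and $\delta$ is small, this forces $\varphi=0$, which contradicts $\psi\ne0$. $\square$

## 8. Remarks

We conclude with bounded solutions. Their singularities need not be removable either, as the following example shows.

Write $x=(x_1,x')$ with $x'\in\mathbf R^m$. By the Cauchy–Kovalevskaya theorem, there is an analytic function $\xi(x',t)$ near the origin such that
$$H_1[\xi]=mt,\qquad\xi(x',0)=0,\qquad\xi_t(x',0)=\tfrac14|x'|^2,$$
where $H_1$ acts in the variables $(x',t)$. Its Taylor series begins with $\frac14t|x'|^2+\frac m{12}t^3$. So $\xi_t>0$ in a punctured neighbourhood of the origin, and the relation $x_1=\xi(x',u)$ defines a continuous function $u(x)$, analytic for $x\ne0$. Its subgraph is $\{x_1>\xi(x',t)\}$, whose boundary has mean curvature $mt$. Thus $u$ solves (1.1) for $x\ne0$, while
$$u(x_1,0)\sim(12x_1/m)^{1/3}\qquad\text{as }x_1\to0.$$

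In low dimensions, a vertical tangent plane of this kind is the only possible bounded singularity.

**Theorem 8.1.** *Let $2\le n\le6$, and let $u$ be a bounded solution of (1.1) in $B_\rho\setminus\{0\}$. Then $u$ extends continuously to the origin, and its graph is an analytic hypersurface. The singularity is removable if and only if the tangent plane at $(0,u(0))$ is not vertical.*

**Proof.** The field $N$ and its divergence are bounded. Cutting off $N$ near the axis, we see as in Lemma 2.2 that the subgraph is a $\Lambda$-minimizer in all of $B_\rho\times\mathbf R$. By Lemma 2.1, $\overline\Sigma$ is a $C^{1,\gamma}$ hypersurface. Its generalized mean curvature is bounded and equals $mt$ almost everywhere, so it is analytic.

The intersection of $\overline\Sigma$ with the axis is the interval between $\liminf_{x\to0}u$ and $\limsup_{x\to0}u$. A relatively closed analytic hypersurface containing a segment of the axis contains the whole axis. This is impossible since $u$ is bounded. So the interval is a point, and the last assertion follows from the implicit function theorem. $\square$

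For $n\le6$, and in particular in the physical case $n=2$, Theorems 6.1 and 8.1 account for all isolated singularities of (1.1). Each one is removable, is a vertical point of an analytic hypersurface, or has the form (1.2), and all three cases occur. We have not determined the structure of bounded singularities for $n\ge7$. Our results are local, and we do not claim that the solutions of Theorem 7.1 extend to all of $\mathbf R^n\setminus\{0\}$.

## References

[A] W.K. Allard, On the first variation of a varifold, Ann. of Math. 95 (1972), 417–491.

[B] L. Bers, Isolated singularities of minimal surfaces, Ann. of Math. 53 (1951), 364–386.

[BV] M.-F. Bidaut-Véron, Global existence and uniqueness results for singular solutions of the capillarity equation, Pacific J. Math. 125 (1986), 317–333.

[CGS] L. Caffarelli, B. Gidas and J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, Comm. Pure Appl. Math. 42 (1989), 271–297.

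[CHS] L. Caffarelli, R. Hardt and L. Simon, Minimal surfaces with isolated singularities, Manuscripta Math. 48 (1984), 1–18.

[CF1] P. Concus and R. Finn, A singular solution of the capillary equation, I: Existence, Invent. Math. 29 (1975), 143–148.

[CF2] P. Concus and R. Finn, A singular solution of the capillary equation, II: Uniqueness, Invent. Math. 29 (1975), 149–160.

[DTW] Q. Dai, N.S. Trudinger and X.-J. Wang, The mean curvature measure, J. Eur. Math. Soc. 14 (2012), 779–800. Numbering as in arXiv:0912.0341.

[DM] M.G. Delgadino and F. Maggi, Alexandrov's theorem revisited, Anal. PDE 12 (2019), 1613–1642.

[F] R. Finn, Equilibrium Capillary Surfaces, Springer, New York, 1986.

[G] E. Giusti, Minimal Surfaces and Functions of Bounded Variation, Birkhäuser, Boston, 1984.

[KKS] N. Korevaar, R. Kusner and B. Solomon, The structure of complete embedded surfaces with constant mean curvature, J. Differential Geom. 30 (1989), 465–503.

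[M] F. Maggi, Sets of Finite Perimeter and Geometric Variational Problems, Cambridge Univ. Press, 2012.

[MR] S. Montiel and A. Ros, Compact hypersurfaces: the Alexandrov theorem for higher order mean curvatures, in Differential Geometry, Pitman Monogr. Surveys Pure Appl. Math. 52, Longman, 1991, 279–296.

[N] R. Nickolov, Uniqueness of the singular solution to the capillary equation, Indiana Univ. Math. J. 51 (2002), 127–169.

[PQS] P. Poláčik, P. Quittner and P. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems, I, Duke Math. J. 139 (2007), 555–579.

[RR] C. Riera and E. Risler, Axisymmetric capillary surfaces as a dynamical system, Nonlinearity 15 (2002), 1843–1879.
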